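\documentclass[11pt,leqno]{article}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[margin=1in]{geometry}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\les}{\lesssim}
\newcommand{\pa}{\partial}
\newcommand{\pab}{\bar\partial}
\newcommand{\ve}{\varepsilon}
\newcommand{\si}{\sigma}
\newcommand{\ga}{\gamma}
\newcommand{\de}{\delta}
\newcommand{\ka}{\kappa}
\newcommand{\la}{\lambda}
\newcommand{\Lb}{\underline L}
\newcommand{\ab}{\underline\alpha}
\newcommand{\eb}{\underline\eta}
\newcommand{\Boxr}{\widetilde\Box}
\newcommand{\G}{{\mathcal G}}
\newcommand{\Sp}{{\mathcal S}}
\newcommand{\DD}{{\mathcal D}}
\newcommand{\CC}{{\mathcal C}}
\newcommand{\WW}{{\mathcal W}}
\newcommand{\ZZ}{{\mathcal Z}}
\newcommand{\EE}{{\mathcal E}}
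\newcommand{\RR}{{\mathcal R}}
\newcommand{\Lie}{{\mathcal L}}
\newcommand{\bF}{{\mathbf F}}
\newcommand{\bT}{{\mathbf T}}
\newcommand{\jr}{\langle r\rangle}

\begin{document}
\title{Global stability of Minkowski space-time\\ for the Einstein--Yang--Mills equations}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\section{Introduction}
This paper proves that Minkowski space-time is globally stable as a solution of the
Einstein--Yang--Mills equations in $3+1$ dimensions,
\begin{equation}\label{EYM}
\operatorname{Ric}(g)_{\mu\nu}=2\langle F_{\mu\alpha},F_\nu{}^\alpha\rangle
-\tfrac12 g_{\mu\nu}\langle F_{\alpha\beta},F^{\alpha\beta}\rangle,\qquad d_A*_gF=0 .
\end{equation}
The connection $A$ takes values in the Lie algebra $\mathfrak g$ of a compact Lie group, and
$\langle\,,\rangle$ is an invariant inner product on $\mathfrak g$. The curvature
$F_{\mu\nu}=\pa_\mu A_\nu-\pa_\nu A_\mu+[A_\mu,A_\nu]$ satisfies $d_AF=0$, where $d_A$ is the
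covariant exterior derivative.

Cauchy data on $\mathbb R^3$ consist of a metric $\bar g$, a second fundamental form $\bar k$, a
connection $\bar A$ with curvature $\bar F$, and an electric field $\bar E_i=F(\mathbf n,\pa_i)$, where
$\mathbf n$ is the future unit normal. They are subject to the constraints
\begin{gather*}
\operatorname{Scal}(\bar g)-|\bar k|^2+(\operatorname{tr}\bar k)^2=2|\bar E|^2+\langle\bar F_{ij},\bar F^{ij}\rangle,\\
\bar\nabla^j\bar k_{ij}-\bar\nabla_i\operatorname{tr}\bar k=-2\langle \bar E^j,\bar F_{ij}\rangle,\qquad
\bar\nabla^i\bar E_i+[\bar A^i,\bar E_i]=0 .
\end{gather*}

\noindent{\bf The stability problem.} {\it Show that small asymptotically flat data have a causally
geodesically complete development in which $g$ tends to the Minkowski metric $m$ and $F$ tends to zero.}
\medskip

In vacuum this is the theorem of Christodoulou and Klainerman \cite{CK2}. Lindblad and Rodnianski
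\cite{LR} gave a proof in wave coordinates which also allows a scalar field. Abelian gauge fields were
treated by Zipser \cite{Zi}, Loizelet \cite{Lo} and Speck \cite{Sp}, and with a charged scalar field by
Kauffman and Lindblad \cite{KL}. For Yang--Mills fields on the fixed Minkowski background see
\cite{GS,CBC,EM,Shu,WYY}; small charged data are considered in \cite{Shu}.

For the coupled non-abelian system, Friedrich \cite{Fr} proved stability to the future of a hyperboloid
for conformally regular data. For asymptotically flat data, Mondal and Yau \cite{MY} and Ghanem
\cite{Gh2} proved stability in the {\it exterior} of an outgoing light cone, and Ghanem \cite{Gh1} treated
higher dimensions. A preprint of Jia and Guo \cite{JG} announces small data global existence for the
$\mathfrak{su}(2)$ Einstein--Yang--Mills--Higgs system in the Lorenz gauge. We have not verified it and
do not use it. The later accounts \cite{Gh3,Sh} record only exterior results for asymptotically flat data
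in $3+1$ dimensions.

The difficulty inside the cone is one of scaling. Commuting the Yang--Mills equations with a Lorentz
vector field $Z$ produces the current $[i_ZF\wedge F]$, of size $t|F|^2$. The critical rate of decay for
$F$ is therefore $t^{-2}$. The energies of \cite{LR} give only $t^{-3/2}$ in the interior, because their
weight cannot increase towards the inside of the cone. This restriction on the weight is the reason
given in \cite{Gh2} for working in the exterior. There is a second difficulty outside the cone. A
non-abelian field is its own source in the Gauss constraint, so $\bar E$ has in general a Coulomb tail
$Qx/r^3$. This tail is exactly of critical size.

We solve the problem in the whole space-time, for every compact group, with the charge included.

\begin{theorem}\label{main}
Let $0<\ga\le1/8$, let $N\ge7000/\ga$ be an integer, and put $\de=1/(100N)$. There are
$\ve_0,C>0$ with the following property. Let $(\bar g,\bar k,\bar A,\bar E)$ be a smooth solution of the
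constraints on $\mathbb R^3$. Suppose that for some $M\in\mathbb R$ and $Q\in\mathfrak g$ with
$|M|+|Q|\le\ve\le\ve_0$, and all $k\le N+2$,
\begin{equation}\label{data}
\begin{aligned}
\big|\pa_x^k\big(\bar g_{ij}-(1+2M/\jr)\de_{ij}\big)\big|+|\pa_x^k\bar A|&\le\ve\jr^{-1-\ga-k},\\
|\pa_x^k\bar k|+\big|\pa_x^k\big(\bar E_i-Qx_i/\jr^3\big)\big|&\le\ve\jr^{-2-\ga-k},
\end{aligned}
\end{equation}
where $\jr=(1+|x|^2)^{1/2}$. Then the maximal globally hyperbolic development of the data under
\eqref{EYM} is causally geodesically complete and has global wave coordinates $(x^0,x)$. Let
$t=x^0+O(|M|\log(2+r))$ be the time function defined in \eqref{time}. For $t\ge0$,
\begin{align}
|g-m|&\le C\ve(1+t+r)^{-1+2\de}\big(1+(t-r)_+\big)^{1/2},\label{thm1}\\
|\pa g|&\le C\ve(1+t+r)^{-1+2\de}(1+|t-r|)^{-1/2},\label{thm2}\\
|F|&\le \frac{C\ve}{(1+t+r)(1+|t-r|)^{1+\ga/100}}+\frac{C|Q|}{(1+t+r)^2}\,\mathbf 1_{\{r\ge t\}}.\label{thm3}
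\end{align}
The corresponding estimates hold to the past.
\end{theorem}

The metric data have the same fall-off as in \cite{LR}, and $\ga$ may be arbitrarily small. By
\eqref{thm3}, the field decays faster than the critical rate in $r\le t/2$ even when $Q\ne0$. We have not
tried to optimize $N$ or the exponents.

\begin{remark}
Charged data are easily produced by the conformal method \cite{CB}. Take
$v=\zeta(r)(x_1dx_2-x_2dx_1)\neq0$ with compact support, and $\xi_1,\xi_2\in\mathfrak g$ with
$[\xi_1,\xi_2]\ne0$. For small $s$ put $\bar A=sv\xi_1$ and $\hat E=sv\xi_2+d_{\bar A}\phi$, where
$\phi\to0$ is determined by the Euclidean Gauss constraint. The charge of $\hat E$ is
$-(4\pi)^{-1}s^2\|v\|_{L^2}^2[\xi_1,\xi_2]+O(s^3)$. These fields are invariant under $x\mapsto-x$, so the
total momentum vanishes and the momentum constraint has a solution which is $O(r^{-3})$. Solving the
Lichnerowicz equation gives data satisfying \eqref{data} with $Q\neq0$.
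\end{remark}

\section{Strategy of the proof and plan of the paper}
\subsection{Notation}
Parameters:
\begin{itemize}
\item $\ka=\ga/10$, $\ \la=7/N\le\ka/100$, $\ \de=1/(100N)$, $\ \nu=25\de$, $\ n=N-4$.
\item Constants in $\les$, $\approx$ and $O(\cdot)$ depend only on $\ga$, $N$ and $\mathfrak g$.
\end{itemize}
Coordinates and frame:
\begin{itemize}
\item $r=|x|$, $\omega=x/r$, $q=r-t$, $q_\mu=\pa_\mu q$, $q_-=\max(-q,0)$, and
\[
\si=1+|q|,\qquad \tau=2t+(1+t^2+r^2)^{1/2}\approx1+t+r,\qquad \beta=\tau^{3\de}\si^{-1/2}.
\]
\item $\DD_T=\{t\ge0,\ \tau\le T\}$. Since $\pa_t\tau\ge2$ and $0\le\pa_r\tau\le1$, the level sets of
$\tau$ are uniformly spacelike.
\item $L=\pa_t+\pa_r$, $\Lb=\pa_t-\pa_r$, and $S_1,S_2$ are orthonormal and tangent to the spheres.
\item $R$ is the derivative in $q$ at fixed $(\tau,\omega)$. It is a bounded combination of $L$ and $\Lb$,
with $Rq=1$ and $Rr>0$. The {\it $R$-segment} of a point of $\DD_T$ is the integral curve of $R$ from
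that point to $t=0$. It stays in $\DD_T$.
\item $\WW=\{\si\le\tau^{1-\ka},\ \tau\ge\tau_0\}$ is the {\it wave zone}, where $\tau_0$ is a large constant.
\end{itemize}
Derivatives:
\begin{itemize}
\item From now on indices are moved with $m$, and $*$ is the Hodge operator of $m$. The norm $|\cdot|$
is the Euclidean norm of the components in the coordinates $(t,x)$.
\item $D=\pa+[A,\cdot\,]$ acts on these components, with $D=\pa$ on real tensors. The derivatives along
$L,S_1,S_2$ are denoted by $\bar D$ or $\pab$.
\item $\ZZ=\{\pa_\mu,\ \Omega_{ij}=x_i\pa_j-x_j\pa_i,\ \Omega_{0i}=t\pa_i+x_i\pa_t,\ S=t\pa_t+r\pa_r\}$.
For $Z\ne S$, $\Lie_Z$ is the Lie derivative with $Z$ replaced by $D_Z$ in the transport term. We put
$\Lie_S=D_S$. Each $\Lie_Z$ obeys the Leibniz rule and annihilates $m$ and $*$.
\item $\Phi_I=\Lie_{Z_1}\cdots\Lie_{Z_k}\Phi$ for $I=(Z_1,\dots,Z_k)$, and $|\Phi|_k=\sum_{|I|\le k}|\Phi_I|$.
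\end{itemize}
Components:
\begin{itemize}
\item The {\it good components} of a two-form $\Phi$ and of a symmetric tensor $\pi$ are measured by
\[
|\Phi|_\G=|dq\wedge\Phi|+|dq\wedge*\Phi|,\qquad |\pi|_\G=|dq\wedge\pi(dq,\cdot)| .
\]
The first controls all null components except $\Phi(\Lb,S_i)$. The second controls $\pi_{LL}$ and
$\pi_{LS_i}$.
\item $|\pi|_\Sp=\sum_{i,j}|\pi_{S_iS_j}|$. We write $|\pa\pi|_\G=\sum_\mu|\pa_\mu\pi|_\G$, and similarly $|\pa\pi|_\Sp$.
\end{itemize}
Norms:
\begin{itemize}
\item For $a\in\{\ga,\de/2\}$ let $w_a=\si^{1+2a}$ for $q\ge0$ and $w_a=\si^{-2\de}$ for $q\le0$. Then
$w_a'(q)\approx w_a/\si$. Set
\[
\|u\|_a^2=\int_{\DD_T}\tau^{-1-2\de}w_a|u|^2\,dxdt,\qquad d\mu_a=\tau^{-3-2\de}\si^{-2}w_a\,dxdt ,
\]
so that $\|u\|_a=\|\tau\si u\|_{L^2(\mu_a)}$.
\item For $a=\de/2$ we write $w_\flat$, $\|\cdot\|_\flat$ and $\mu$. Note that $w_\ga/\si\le w_\flat\le w_\ga$,
and that $\mu(\DD_T)\les\int_1^\infty\tau^{-1-\de}d\tau\les1$.
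\end{itemize}

\subsection{Strategy of the proof}
We take two ideas from Lindblad and Rodnianski \cite{LR}. The first is to let the energies grow slowly,
and to close the estimates with a separate, sharp decay estimate obtained by integration along null
directions. The second is that a divergence identity turns transversal derivatives of the dangerous
components into tangential ones, after which a Hardy inequality controls the components themselves.
Speck \cite{Sp} used the Maxwell equations in a similar way.

\medskip\noindent{\bf Commutators.}
We apply the second idea to the identities $d_AF=d_A*_gF=0$, in a scale of $L^p$ spaces. Together with
gauge-covariant interpolation, this bounds all the Yang--Mills commutators by the top order energy times
$\sup\tau\si|F|$. So the only sharp information needed about $F$ is the scale-invariant bound
$|F|\les\ve\tau^{-1}\si^{-1}$, with no derivatives on $F$.

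\medskip\noindent{\bf Sharp decay.}
This bound can be proved from the uncommuted equations, in which no bracket appears. Outside the cone we
subtract a Coulomb field whose charge is parallel transported in time. The incoming component
$F(L,S_i)$ has no Coulomb part, and a transport equation carries its improved decay across the wave
zone. This controls the flux of conformal energy into the interior, and so gives better than critical
decay there. A second transport equation then gives the bound in the wave zone.

\medskip\noindent{\bf The mass.}
A bound with the exact weight $\si^{-1}$ requires the cones $q=\text{const}$ to follow the logarithmic
bending of the true cones. We arrange this by changing the time function.

\medskip
Several other tools are borrowed. Coordinates adapted to the Schwarzschild cones and modified Lie
derivatives were used in \cite{Li,LT,KL}. Subtraction of an abelian charge is used in \cite{LS}. Null
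components of two-forms go back to \cite{CK1}, the conformal energy of Yang--Mills fields to \cite{GS},
and the use of the weight $w(q)$ to gain tangential derivatives to \cite{Al}. We work with weighted
space-time norms as in \cite{HV}. The interpolation argument follows \cite[\S12]{Ha}.

In {\bf Section 3} we write the reduced equations. {\bf Sections 4 and 5} contain the algebraic and
linear estimates, and {\bf Section 6} the estimate for the Yang--Mills commutators. The continuity argument
is set up in {\bf Section 7} and closed in {\bf Sections 8 and 9}. The Hardy and interpolation
inequalities are proved in the appendices.

\section{The Einstein--Yang--Mills equations in wave coordinates}
In wave coordinates $(x^0,x)$, with coordinate derivatives $\pa'_\mu$, let
$H^{\mu\nu}=\sqrt{|\det g|}\,g^{\mu\nu}-m^{\mu\nu}$. The wave coordinate condition is
\begin{equation}\label{gauge}
\pa'_\mu H^{\mu\nu}=0 .
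\end{equation}
Under this condition the Einstein equations take the form
\begin{equation}\label{reduced}
(m+H)^{\alpha\beta}\pa'_\alpha\pa'_\beta H_{\mu\nu}
=P(\pa'_\mu H,\pa'_\nu H)+\mathcal Q_{\mu\nu}(\pa'H,\pa'H)+4\bT_{\mu\nu}(F,F)+\dots
\end{equation}
Here $P(\pi,\theta)=\frac12\pi^{\alpha\beta}\theta_{\alpha\beta}-\frac14\operatorname{tr}\pi\operatorname{tr}\theta$,
and $\mathcal Q_{\mu\nu}$ is a combination of the classical null forms. The symmetric bilinear form $\bT$ is given by
$\bT_{\mu\nu}(F,F)=\langle F_{\mu\alpha},F_\nu{}^\alpha\rangle-\frac14m_{\mu\nu}\langle F_{\alpha\beta},F^{\alpha\beta}\rangle$.
The dots stand for quadratic forms in $\pa'H$ or in $F$ whose coefficients are smooth in $H$ and vanish at
$H=0$. This is the structure in \cite[Proposition 3.1]{LR}, written for $H$. It can also be read off from
the explicit formula in \cite[\S2.1]{Bl}, using \eqref{gauge} to complete the null forms.

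On $x^0=0$ we set $g_{ij}=\bar g_{ij}$, $g_{0i}=0$ and $g_{00}=-(1-2M/\jr)$. The first time derivatives
are then determined by $\bar k$ and \eqref{gauge}.

We use the standard local theory \cite{CB,Ma}. In the temporal gauge $A_0=0$, the reduced equations
form a quasilinear symmetric hyperbolic system for $(H,\pa'H,A,F)$, with domains of dependence determined
by $g$. The constraints and \eqref{gauge} propagate. A smooth solution in a compact lens-shaped domain
with uniformly spacelike leaves continues as long as $H$ is small and the unknowns are bounded in $C^1$.
The temporal gauge is used only for this purpose. All our estimates are gauge invariant.

\medskip
Let $\chi$ be a smooth function of $r/(1+t)$ which is $0$ below $1/8$ and $1$ above $1/4$. Put
\[
H=H^0+H^1,\qquad (H^0)^{\mu\nu}=-\frac{4M\chi}{r}\,\de^\mu_0\de^\nu_0,\qquad
\CC=\Big\{\frac18\le \frac r{1+t}\le\frac14\Big\}.
\]
On $\CC$ we have $\si\approx\tau$ and $w_\ga\les1$. Hence
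\begin{equation}\label{cut}
|\Box H^0|_N\les\ve\tau^{-3}\mathbf 1_\CC,\qquad
|\operatorname{div}H^0|_N\les\ve\tau^{-2}\mathbf 1_\CC,\qquad \|\tau^{-2}\mathbf 1_\CC\|_\ga\les1 .
\end{equation}
The time function $t$ is defined by
\begin{equation}\label{time}
x^0=t+2M\psi(t,r),\qquad \psi=\zeta_0(t)\,\zeta_1(r/t)\log r .
\end{equation}
Here $\zeta_0,\zeta_1$ are smooth, $\zeta_0=0$ for $t\le2$, $\zeta_0=1$ for $t\ge4$, and $\zeta_1$ is
supported in $[1/2,2]$ and equals $1$ on $[3/4,5/4]$. For small $M$ this is a diffeomorphism of the
half-space, equal to the identity near $t=0$. We have $\pa'_\mu=\pa_\mu+e_\mu^\alpha\pa_\alpha$, where
\[
e^\alpha_\mu=-\frac{2M\de_0^\alpha\,\pa_\mu\psi}{1+2M\pa_t\psi},\qquad |e|_N+\tau|\pa e|_N\les\ve\tau^{-1+\de}.
\]
On the support of $e$ the tensor $H^0$ does not depend on $t$, so $\pa'$ and $\pa$ agree on $H^0$ and on its
derivatives.

We keep the functions $H^{\mu\nu}$ as unknowns and treat them as the components of a tensor in the
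coordinates $(t,x)$. The form $F$ is transformed in the usual way. Define
\[
(m+K)^{\alpha\beta}=(\de^\alpha_\mu+e^\alpha_\mu)(\de^\beta_\nu+e^\beta_\nu)(m+H)^{\mu\nu},\qquad
\Boxr=(m+K)^{\alpha\beta}\pa_\alpha\pa_\beta .
\]
Then $m+K$ is a positive multiple of $g^{-1}$ in the coordinates $(t,x)$, and \eqref{reduced} becomes
\begin{equation}\label{H1eq}
\Boxr H^1_{\mu\nu}=P(\pa_\mu H,\pa_\nu H)+\mathcal Q_{\mu\nu}(\pa H,\pa H)+4\bT_{\mu\nu}(F,F)+\RR_{\mu\nu}.
\end{equation}
The remainder $\RR$ is a finite sum of terms of the types
\begin{equation}\label{rem}
\phi_0(H,e)\,\pa H\,\pa H,\qquad \phi_0(H,e)\langle F,F\rangle,\qquad \phi_1(H,e)\,\pa e\,\pa H^1,\qquad
H\,\pa^2H^0,\qquad \Box H^0,
\end{equation}
with $\phi_0,\phi_1$ smooth and $\phi_0(0,0)=0$.

The Hodge operator on two-forms is conformally invariant. Therefore $*_g=*+B$, where $B$ is a smooth
function of $K$. We split $B=B'(K)+B''$, with $B''=O(|K|^2)$ and
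\begin{equation}\label{Bprime}
B'(\pi)\Phi=*\big(\pi_\mu{}^\alpha\Phi_{\alpha\nu}+\pi_\nu{}^\alpha\Phi_{\mu\alpha}
-\tfrac12\operatorname{tr}\pi\,\Phi_{\mu\nu}\big).
\end{equation}

At $t=0$ the terms of order $1/r$ in $H$ agree with $H^0$. So $H^1$ and $\pa_tH^1$ obey bounds like the
first and second lines of \eqref{data}. Expressing higher time derivatives through the equations gives
\begin{equation}\label{init}
|H^1|_N+\tau|\pa H^1|_N\les\ve\tau^{-1-\ga},\qquad |F|_N+|*_gF|_N\les\ve\tau^{-2}\qquad\text{on }t=0 .
\end{equation}

Let $K^0$ be the value of $K$ when $H=H^0$. The next lemma is the reason for \eqref{time}.

\begin{lemma}\label{K0}
For $|I|\le N$ we have $\ \si^{-1}|K^0_I|_\G+\tau^{-1}|K^0_I|+|\pa K^0_I|\les\ve\tau^{-2+\de}$.
\end{lemma}
\begin{proof}
The bounds for the last two terms are immediate. They imply the first wherever $\si\approx\tau$, so we
may assume that $|q|\le t/4$ and $t\ge4$. There $dt=dx^0-2M\,dr/r$, and
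\[
K^0=-\frac{2M}r(\pa_t\otimes L+L\otimes\pa_t)+\frac{4M^2}{r^2}\,\pa_t\otimes\pa_t .
\]
Since $rL=S+q\pa_t$, we can write $K^0=S\otimes Y+Y\otimes S+\pi$ with $|Y|_N\les\ve\tau^{-2}$ and
$|\pi|_N\les\ve\si\tau^{-2}$. Each $\Lie_ZS$ is $0$, $S$ or some $\pa_\mu$, so $K^0_I$ has the same form.
It remains to note that $Sq=q$ and that the one-form dual to $S$ is $r\,dq+q\,dt$.
\end{proof}

\section{The null frame and the vector fields}
Let $Z_r=\omega^i\Omega_{0i}$. Then
\begin{equation}\label{Zid}
(t+r)L=S+Z_r,\qquad q\Lb=Z_r-S,\qquad
\pa_i-\omega_i\pa_r=\frac{\omega^j\Omega_{ji}}r=\frac{\Omega_{0i}-\omega_iZ_r}{t}.
\end{equation}
The fields $\pa_\mu-q_\mu R$ are tangent to the cones $q=\text{const}$, and $Rq_\mu=0$. Consequently
\begin{equation}\label{basic}
\si|D\Phi|+\tau|\bar D\Phi|\les|\Phi|_1,\qquad d_A\Phi=D_R(dq\wedge\Phi)+O(|\bar D\Phi|).
\end{equation}

\begin{lemma}\label{null}
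Let $\pi,\theta$ be symmetric tensors, let $\Phi,\Theta$ be $\mathfrak g$-valued two-forms, and let $Z\in\ZZ$. Then
\begin{align}
|\pi^{\alpha\beta}\pa_\alpha\pa_\beta\phi|&\les\big(\si^{-1}|\pi|_\G+\tau^{-1}|\pi|\big)|\pa\phi|_1,\label{n1}\\
|P(\pi,\theta)|&\les|\pi|_\Sp|\theta|_\Sp+|\pi(dq,\cdot)||\theta|+|\pi||\theta(dq,\cdot)|,\label{n2}\\
|\bT(\Phi,\Theta)|_\Sp&\les|\Phi|_\G|\Theta|+|\Phi||\Theta|_\G,\label{n3}\\
|dq\wedge B'(\pi)\Phi|&\les|\pi|_\G|\Phi|+|\pi||\Phi|_\G,\label{n4}\\
|[i_Z\Phi\wedge\Theta]|&\les\tau|dq\wedge\Phi||\Theta|+\tau|\Phi||dq\wedge\Theta|+\si|\Phi||\Theta|,\label{n5}\\
\si|D_R\Phi|_\G&\les\textstyle\sum_{|I|\le1}|\Phi_I|_\G .\label{n6}
\end{align}
\end{lemma}
\begin{proof}
For \eqref{n1} write $\pa_\mu=q_\mu R+(\pa_\mu-q_\mu R)$ and use \eqref{basic}.

If $\pi(dq,\cdot)=\theta(dq,\cdot)=0$, then $\pi$ and $\theta$ are spanned by products of $L,S_1,S_2$. Their
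traces and their inner product then involve only angular components. This gives \eqref{n2}.

If $|\Phi|_\G=|\Theta|_\G=0$, then $\Phi=dq\wedge\varphi$ and $\Theta=dq\wedge\vartheta$ with
$\varphi,\vartheta$ angular. Then $\bT(\Phi,\Theta)$ is a multiple of $dq\otimes dq$, which gives \eqref{n3}.

For \eqref{n4} note that $|dq\wedge*\Theta|\approx|q^\mu\Theta_{\mu\,\cdot}|$ for every two-form $\Theta$.
Also $q^\mu\pi_\mu{}^\alpha=cq^\alpha+O(|\pi|_\G)$ with $|c|\les|\pi|$. Now contract the bracket in
\eqref{Bprime} with $q^\mu$.

For \eqref{n5} use $\Phi=dq\wedge i_R\Phi+i_R(dq\wedge\Phi)$ and the same identity for $\Theta$. The terms
containing $dq\wedge\Phi$ or $dq\wedge\Theta$ are bounded using $|Z|\les\tau$. The remaining term is
$(Zq)[i_R\Phi\wedge dq\wedge i_R\Theta]$, and $|Zq|\les\si$.

By \eqref{Zid}, $\si R$ is a bounded combination of $\pa_t$, $\omega^i\pa_i$, $S$ and $Z_r$. The difference
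$\omega^i\Lie_{\Omega_{0i}}\Phi-D_{Z_r}\Phi$ is the action on $\Phi$ of the infinitesimal boost in the
$(t,r)$-plane, which is diagonal in the null frame. This gives \eqref{n6}.
\end{proof}

\begin{lemma}\label{comm}
With constant coefficients $c$,
\begin{equation}\label{commwave}
\Boxr\phi_I=\sum_{|J|\le|I|}c\,(\Boxr\phi)_J+\sum_{|J|+|J'|\le|I|,\ |J'|<|I|}c\,K_J^{\alpha\beta}\pa_\alpha\pa_\beta\phi_{J'} .
\end{equation}
If $d_A\Phi=0$, then
\begin{equation}\label{commYM}
d_A\Phi_I=\sum_{Z\in\ZZ}\ \sum_{|J|+|J'|<|I|}c\,[i_ZF_J\wedge\Phi_{J'}].
\end{equation}
\end{lemma}
\begin{proof}
Let $c_S=1$ and $c_Z=0$ otherwise. From $[D_\mu,D_\nu]=[F_{\mu\nu},\cdot\,]$ we get
$D\Lie_Z\Phi=(\Lie_Z+c_Z)D\Phi-[i_ZF,\Phi]$. Hence
\[
\Boxr\Lie_Z\phi=(\Lie_Z+2c_Z)\Boxr\phi-(\Lie_ZK)^{\alpha\beta}\pa_\alpha\pa_\beta\phi,\qquad
d_A\Lie_Z\Phi=(\Lie_Z+c_Z)d_A\Phi-[i_ZF\wedge\Phi].
\]
Both formulas follow by induction, because $\Lie_{Z'}Z$ lies in the linear span of $\ZZ$.
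\end{proof}

\section{Weighted energy estimates}
\begin{prop}\label{energy}
Let $a\in\{\ga,\de/2\}$. Suppose that on $\DD_T$, with $\ve'$ sufficiently small,
\begin{equation}\label{Khyp}
\si^{-1}|K|_\G+|\pa K|_\G+|\pab K|\le\ve'\tau^{-1},\qquad \si^{-1}|K|+|\pa K|\le\ve'(\tau\si)^{-1/2}.
\end{equation}
Then for all functions $\phi$, all connections $A$ and all $\mathfrak g$-valued two-forms $\Phi$,
\begin{align}
\|\pa\phi\|_a^2+\big\|(\tau/\si)^{1/2}\pab\phi\big\|_a^2&\les\int_{t=0}\tau^{-2\de}w_a|\pa\phi|^2dx+\|\tau\Boxr\phi\|_a^2,\label{en1}\\
\|\Phi\|_a^2+\big\|(\tau/\si)^{1/2}|\Phi|_\G\big\|_a^2&\les\int_{t=0}\tau^{-2\de}w_a|\Phi|^2dx
+\|\tau\, d_A\Phi\|_a^2+\|\tau\, d_A*_g\Phi\|_a^2.\label{en2}
\end{align}
\end{prop}
\begin{proof}
Let $(u,v,s)$ stand for $(|\pa\phi|,|\pab\phi|,|\Boxr\phi|)$ in the first case and for
$(|\Phi|,|\Phi|_\G,|d_A\Phi|+|d_A*_g\Phi|)$ in the second. We construct a vector field $J$ with $|J|\les u^2$ and
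\begin{equation}\label{current}
\begin{gathered}
-J\tau\ge cu^2,\qquad Jq\ge cv^2-C\big(|K|_\G u^2+|K|uv+|K|^2u^2\big),\\
|\pa_\alpha J^\alpha|\les su+\big(|\pa K|_\G+|\pab K|+|K||\pa K|\big)u^2+|\pa K|uv .
\end{gathered}
\end{equation}

In the first case take
$J^\alpha=(m+K)^{\alpha\beta}\pa_\beta\phi\,\pa_t\phi-\frac12\de^\alpha_0(m+K)(d\phi,d\phi)$. When $K=0$ we have
$Jq\approx|\pab\phi|^2$. In general
\[
\pa_\alpha J^\alpha=\Boxr\phi\,\pa_t\phi+(\pa_\alpha K^{\alpha\beta})\pa_\beta\phi\,\pa_t\phi-\tfrac12(\pa_tK)(d\phi,d\phi).
\]
Splitting each $\pa_\mu$ into $q_\mu R$ and a tangential part gives \eqref{current}.

In the second case let $J$ be dual, with respect to $dtdx$, to the three-form
\[
\pm\tfrac12\big(\langle i_{\pa_t}\Phi\wedge*_g\Phi\rangle-\langle i_{\pa_t}{*_g\Phi}\wedge\Phi\rangle\big).
\]
The sign is chosen so that $J^\alpha=\bT^\alpha{}_0(\Phi,\Phi)$ when $K=0$. In that case $Jq\approx|\Phi|_\G^2$. For
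$K\ne0$, $Jq$ changes by $O(|\Phi||dq\wedge B\Phi|+|B\Phi||dq\wedge\Phi|)$. Cartan's formula
$d_Ai_{\pa_t}+i_{\pa_t}d_A=D_t$ and the symmetry of $\langle\,\cdot\wedge*_g\,\cdot\,\rangle$ give
\[
|\pa_\alpha J^\alpha|\les su+|\langle(\pa_tB)\Phi\wedge\Phi\rangle|
\les su+|dq\wedge(\pa_tB)\Phi|\,|\Phi|+|\pa B||\Phi||dq\wedge\Phi| .
\]
So \eqref{current} follows from \eqref{n4}.

Now let $\varpi=\tau^{-2\de}w_a(q)$. Then $J\varpi=-2\de\tau^{-1}\varpi J\tau+\tau^{-2\de}w_a'Jq$. By
\eqref{Khyp} and \eqref{current},
\[
\pa_\alpha(\varpi J^\alpha)\ge(c-C\ve')\,\varpi\,(\tau^{-1}u^2+\si^{-1}v^2)-C\varpi su .
\]
Integrate over $\DD_T$. The flux through $\tau=T$ is nonpositive, and the Cauchy--Schwarz inequality
finishes the proof.
\end{proof}

\section{The Yang--Mills commutators}
Both members of the pair $\bF=(F,*_gF)$ are $d_A$-closed. In this section we use only this fact and
\eqref{init}. Define
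\[
f_k=\tau\si|\bF|_k,\qquad b_k=\tau^2\sum_{|I|\le k}|dq\wedge\bF_I|,\qquad j_k=\tau^2\si\sum_{|I|\le k}|d_A\bF_I| .
\]
From \eqref{commYM} and \eqref{n5}, and from \eqref{basic} and $R\tau=0$, we get
\begin{equation}\label{system}
j_k\les\sum_{l+l'<k}(b_l+f_l)f_{l'},\qquad \si|Rb_k|\les f_{k+1}+j_k,\qquad b_k\big|_{t=0}\les\ve .
\end{equation}
In particular $j_0=0$. Let $T\ge T_0$, with $T_0$ as in Appendix \ref{appB}.

\begin{prop}\label{tame}
Let $\ve\le\Delta\le1$.

{\rm(a)} If $\sup_{\DD_T}f_0+\|f_N\|_{L^2(\mu)}\les\Delta$, then
\begin{equation}\label{tame1}
\sum_{|I|\le N}\|\tau\,d_A\bF_I\|_\flat+\sum_{k+l\le N}\big\|\tau|F|_k|F|_l\big\|_\ga\les\Delta^2 .
\end{equation}

{\rm(b)} Let $k<N$. If $f_{k+1}\les\Delta\ell$ on an $R$-segment, with a constant $\ell\ge1$, then
$b_k\les\Delta\big(\ell\log(1+\tau)\big)^{k+1}$ on that segment.
\end{prop}
\begin{proof}
(a) Let $p_k=2N/k$, and take all $L^p$ norms with respect to $\mu$. By \eqref{GNglobal},
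$\|f_k\|_{p_k}\les\Delta$ for $k\le N$. We claim that
\[
\|j_k\|_{p_k}\les\Delta^2\quad(k\le N),\qquad \|b_k\|_{p_{k+1}}\les\Delta\quad(k<N).
\]
Suppose that the second bound holds for all indices below $k$. If $l+l'<k$, then
$1/p_{l+1}+1/p_{l'}\le1/p_k$. Since $\mu(\DD_T)\les1$, H\"older's inequality and \eqref{system} give the
first bound for $k$. If $k<N$, Lemma \ref{hardy} then gives
\[
\|b_k\|_{p_{k+1}}\les\ve+\|f_{k+1}\|_{p_{k+1}}+\|j_k\|_{p_{k+1}}\les\Delta .
\]
Here the boundary term is controlled because $\int_{t=0}\tau^{-4-2\de}w_\flat\,dx<\infty$. This proves the claim.

The first sum in \eqref{tame1} is comparable to $\|j_N\|_2$. Since $w_\ga\si^{-2}\le w_\flat$, each term of
the second sum is at most $\|f_kf_l\|_2\les\|f_k\|_{p_k}\|f_l\|_{p_l}$.

(b) By induction and \eqref{system}, $f_{k+1}+j_k\les\Delta\ell(\ell\log(1+\tau))^k$. Integrate $Rb_k$ from
$t=0$, using $\int dq/\si\les\log(1+\tau)$.
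\end{proof}

\section{The main estimate and beginning of the proof}\label{begin}
Let $W_k=\sum_{|I|\le k}|F_I|_\G$ and
\[
\EE(T)=\sum_{|I|\le N}\Big(\|\pa H^1_I\|_\ga+\|(\tau/\si)^{1/2}\pab H^1_I\|_\ga\Big)
+\big\||F|_N\big\|_\flat+\|(\tau/\si)^{1/2}W_N\|_\flat .
\]

\begin{theorem}\label{boot}
There is a constant $C_0$ such that, for small $\ve$, the solution exists on all of $t\ge0$ and satisfies, for every $T$,
\begin{equation}\label{BA}
\EE(T)\le C_0^{1/2}\ve,\qquad \sup_{\DD_T}\tau\si|F|\le C_0\ve .
\end{equation}
\end{theorem}

By the local theory the solution exists on $\DD_{T_0}$, and there both quantities are $O(\ve)$.
{\bf Until the end of Section \ref{closing} we assume that the solution is smooth on $\DD_T$ for some
$T\ge T_0$, and that \eqref{BA} holds.} Put
\[
\Delta=C_0\ve,\qquad \Delta'=C_0^{1-1/n}\ve .
\]
We take $C_0\ge1$ and $\Delta$ small. Implicit constants do not depend on $C_0$ or $T$. We shall show
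that $\tau\si|F|\les\Delta'$ and $\EE(T)\les\ve+\Delta^2$.

The metric will be measured by two quantities. The first, $U_k=U_k^1+U^0$, bounds all components:
\[
U_k^1=|\pa H^1|_k+\si^{-1}|H^1|_k,\qquad U^0=\ve\tau^{-1}\beta .
\]
The second collects the terms which behave better:
\begin{gather*}
V_k=\Gamma_k+\si^{-1}\Lambda_k+\tau^{-1}|H^1|_k+\tau^{-1/4}U_k,\\
\Gamma_k=\sum_{|I|\le k}\big(|\pab H^1_I|+|(\pa H^1_I)(dq,\cdot)|\big),\qquad
\Lambda_k=\sum_{|I|\le k}|H^1_I(dq,\cdot)| .
\end{gather*}
In $\Gamma_k$ the form $dq$ is contracted with an index of $H^1_I$.

\subsection{Weak decay estimates}
\begin{lemma}\label{weak}
We have $\|U^1_N\|_\ga\les\Delta$. For $k\le N-3$,
\begin{equation}\label{weak1}
U_k^1\les\Delta\tau^{-1+2\de}\begin{cases}\si^{-1-\ga},&q\ge0,\\ \si^{-1/2},&q\le0,\end{cases}
\qquad\quad \tau\si|F|_k\les C_0^{1/2}\ve\,\tau^{2\de}(1+q_-)^{1/2}.
\end{equation}
In particular, for these $k$,
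\begin{equation}\label{weak2}
U_k+|F|_k\les\Delta\tau^{-1}\beta,\qquad \si U_k+\si|F|_k\les\Delta\tau^{-1/4}.
\end{equation}
\end{lemma}
\begin{proof}
The first claim is Lemma \ref{hardy} with $p=2$, $a=\ga$ and $u=\tau|H^1|_N$, together with \eqref{init}.
The bounds for $\pa H^1$ and $F$ follow from \eqref{KS}. The bound for $H^1$ follows by integration along
$R$-segments, again using \eqref{init}.
\end{proof}

\subsection{The wave coordinate condition}
\begin{lemma}\label{Vlem}
We have $V_n\les\Delta\tau^{-1-\ga/2}$ and $\|\beta V_N\|_\ga\les\Delta$.
\end{lemma}
\begin{proof}
By \eqref{gauge}, $\operatorname{div}H^1=-e\,\pa H^1-\operatorname{div}H^0$. The operators $\Lie_Z$ commute
with the divergence up to a constant multiple of it. Moreover
$\operatorname{div}\pi=(R\pi)(dq,\cdot)+O(|\pab\pi|)$. So \eqref{cut} gives
\begin{equation}\label{Gamma}
\Gamma_k\les\sum_{|I|\le k}|\pab H^1_I|+\ve\tau^{-1+\de}|\pa H^1|_k+\ve\tau^{-2}\mathbf 1_\CC,\qquad |R\Lambda_k|\les\Gamma_k .
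\end{equation}
By \eqref{basic} and \eqref{weak1}, $\Gamma_n\les\Delta\tau^{-2+3\de}\si^{-\ga}$ for $q\ge0$ and
$\Gamma_n\les\Delta\tau^{-2+3\de}\si^{1/2}$ for $q\le0$. Integration along $R$-segments gives
\[
\Lambda_n\les\Delta\tau^{-1-\ga+3\de}+\Delta\tau^{-2+3\de}\si^{3/2}.
\]
With Lemma \ref{weak} this proves the pointwise bound.

Next, \eqref{Gamma} gives $\|(\tau/\si)^{1/2}\Gamma_N\|_\ga\les\Delta$, and $\beta\le(\tau/\si)^{1/2}$. We also have
$\beta\tau^{-1}|H^1|_N+\beta\tau^{-1/4}U_N^1\les U^1_N$, and
\[
\|\beta\tau^{-1/4}U^0\|_\ga^2\les\ve^2\int_1^\infty\tau^{-3/2+2\ga+10\de}d\tau\les\ve^2 .
\]
It remains to treat $\beta\si^{-1}\Lambda_N$. Where $q\le-\tau^{1/2}$ we have $\beta\le1$, so this term is
$\les U_N^1$. On the region $q\ge-\tau^{1/2}$ we use $w_\ga/\si\le w_\flat$ and apply Lemma \ref{hardy} to
$u=\tau^{1+3\de}\Lambda_N$. With norms restricted to that region,
\[
\|\beta\si^{-1}\Lambda_N\|_\ga\le\|\tau^{3\de}\si^{-1}\Lambda_N\|_\flat\les\ve+\|\tau^{3\de}\Gamma_N\|_\flat
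\les\ve+\|(\tau/\si)^{1/2}\Gamma_N\|_\ga .
\]
The last step uses $\tau^{6\de}w_\flat\les(\tau/\si)w_\ga$. This holds for $q\ge0$ because $7\de\le2\ga$, and
for $q\le0$ because $\si\les\tau^{1/2}$ there.
\end{proof}

\subsection{Coefficients and products}
In any product whose orders add up to at most $N+1$, at most one factor has order greater than $n$. We
use this without further comment.

\begin{lemma}\label{coef}
For $|I|\le k\le N$,
\begin{gather}
\si^{-1}\big(|H|_k+|e|_k+|K|_k+|B|_k\big)+|\pa H|_k+|\pa K|_k+|\pa B|_k\les U_k,\label{c1}\\
\si^{-1}|K_I|_\G+\tau^{-1}|K_I|+|\pa K_I|_\G+|\pab K_I|+|\pa H^0|_k+|\pa e|_k+\si^{-1}|B''|_k+|\pa B''|_k\les V_k.\label{c2}
\end{gather}
In particular \eqref{Khyp} holds with $\ve'\les\Delta$. Furthermore, for $|J|=k\le N$ and $|J'|=l<N$,
\begin{equation}\label{c3}
|dq\wedge D_R(B_JF_{J'})|+|d_A(B_JF_{J'})|\les V_k|F|_{l+1}+U_kW_{l+1}.
\end{equation}
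\end{lemma}
\begin{proof}
We have $\ve\tau^{-1+\de}\le\si U^0$ and $\ve\tau^{-2+\de}\les\tau^{-1/4}U^0$. With Lemma \ref{K0}, this handles
$H^0$, $e$ and $K^0$. The contribution of $H^1$ is covered by the definitions. The difference $K-K^0-H^1$ is
linear in $H^1$ with coefficients $O(e)$, so it contributes $O(\tau^{-1/4}U_k)$. The same is true of $B''$, by
the chain rule and the second bound in \eqref{weak2}. This proves \eqref{c1} and \eqref{c2}. Then
\eqref{Khyp} follows from \eqref{weak2} and Lemma \ref{Vlem}.

For \eqref{c3} write $B_J=B'(K_J)+B''_J$. The part with $B''_J$ is bounded by \eqref{c2} and \eqref{basic}. By
\eqref{basic} and \eqref{n4}, the other part is bounded by
\[
\big(|\pa K_J|_\G+|\pab K_J|\big)|F_{J'}|+|K_J|_\G|DF_{J'}|+|K_J||\bar DF_{J'}|
+|\pa K_J||F_{J'}|_\G+|K_J||D_RF_{J'}|_\G .
\]
Now apply \eqref{c1}, \eqref{c2}, \eqref{basic} and \eqref{n6}.
\end{proof}

\begin{lemma}\label{prod}
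The estimate \eqref{tame1} holds, and $W_n\les\Delta\tau^{-1-\nu}$. If $k,l\le N$ and $k+l\le N+1$, then
\begin{equation}\label{prod1}
\|\tau U_kV_l\|_\ga+\|\tau U_kW_l\|_\flat+\big\|\tau|F|_kV_l\big\|_\flat\les\Delta^2 .
\end{equation}
\end{lemma}
\begin{proof}
By \eqref{c1}, $|BF|_k\les\sum_{l+l'\le k}\si U_l|F|_{l'}$. With \eqref{weak2} this gives $|\bF|_k\les|F|_k$
for $k\le N-3$, and $|\bF|_N\les|F|_N+U^1_N$. So Proposition \ref{tame}(a) applies.

By \eqref{weak1}, Proposition \ref{tame}(b) applies on the $R$-segment of any point, with $k=n$ and with
$\ell$ equal to the value of $\tau^{2\de}\si^{1/2}$ at that point. Since $*F_I=(*_gF)_I-(BF)_I$,
\[
W_n\les\tau^{-2}b_n+|BF|_n\les\Delta\tau^{-2}(\tau^{3\de}\si^{1/2})^N .
\]
If $\si\le\tau^{1/N}$, this is $\les\Delta\tau^{-5/4}$. If $\si\ge\tau^{1/N}$, then \eqref{weak2} gives
$W_n\les\Delta\tau^{-1-47\de}$. This proves the pointwise bound.

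Consider \eqref{prod1}. If $k\le n$, or if the first factor is $U^0$, bound the first factor by
$\Delta\tau^{-1}\beta$. Then use $\|\beta V_N\|_\ga+\|\beta W_N\|_\flat\les\Delta$. In the remaining case $l\le n$,
so $\tau(V_l+W_l)\les\Delta$, and we use $\|U^1_N\|_\ga+\||F|_N\|_\flat\les\Delta$.
\end{proof}

\subsection{The inhomogeneous terms}
\begin{lemma}\label{source}
For $|I|=k\le N$,
\begin{align}
|\Boxr H^1_I|&\les\sum_{|J|+|J'|\le k}|\pa H^1_J|_\Sp|\pa H^1_{J'}|_\Sp+\sum_{l+l'\le k}|F|_l|F|_{l'}+\RR_k,\label{s1}\\
|\Boxr H^1_I|_\Sp&\les W_k|F|_k+\RR_k,\label{s2}
\end{align}
where
\[
\RR_k=\sum_{l,l'\le k,\ l+l'\le k+1}U_lV_{l'}+\sum_{l+l'+l''\le k}\si U_l|F|_{l'}|F|_{l''}+\ve\tau^{-3}\mathbf 1_\CC .
\]
Moreover $\|\tau\RR_N\|_\ga\les\ve+\Delta^2$.
\end{lemma}
\begin{proof}
Apply \eqref{commwave} to \eqref{H1eq}. By \eqref{n1} and \eqref{c2}, the commutator terms are bounded by
the first sum in $\RR_k$. Derivatives of null forms are sums of null forms, and so are bounded by products
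$|\pab H_J||\pa H_{J'}|$. These also belong to the first sum. So do the first, third and fourth types in
\eqref{rem}, by Lemma \ref{coef} and \eqref{weak2}. The second and fifth types give the other terms of $\RR_k$.

The forms $P$ and $\bT$ are built from $m$. Their Lie derivatives are therefore combinations of
$P(\pa_\mu H_J,\pa_\nu H_{J'})$ and $\bT_{\mu\nu}(F_J,F_{J'})$ with $|J|+|J'|\le k$. Now \eqref{s1} follows from
\eqref{n2}. In the angular components of $P(\pa_\mu H_J,\pa_\nu H_{J'})$ both derivatives are tangential.
Together with \eqref{n3} this gives \eqref{s2}.

For the last claim, the first and third terms of $\RR_N$ are covered by \eqref{prod1} and \eqref{cut}. In
the second term we use $\si U_n+\si U^0\les1$ and \eqref{tame1}. This leaves $U_l^1$ with $l>n$, and then
$\tau\si|F|_{l'}|F|_{l''}\les\Delta^2$.
\end{proof}

\section{Sharp decay estimates}
\begin{prop}[Estimate for the metric]\label{sharpH}
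For $|I|\le N/2$ we have $|\pa H^1_I|_\Sp\les\Delta\tau^{-1}$.
\end{prop}

\begin{prop}[Estimate for the curvature]\label{sharpF}
We have
\begin{equation}\label{goal}
|F|\les\Delta'\tau^{-1}\si^{-1-\ka/10}+|Q|\,\tau^{-2}\,\mathbf 1_{\{q\ge0\}} .
\end{equation}
\end{prop}

We fix $\tau_0$ so large that $r\approx t\approx\tau$ on $\WW$ and $\WW\cap\CC=\emptyset$. Following $L$
backwards from a point of $\WW\cap\DD_T$ keeps $\si$ fixed and decreases $\tau$. So we stay in $\DD_T$ and
reach $\pa\WW$ at a value $\tau_1$ with $\si\approx\tau_1^{1-\ka}$.

\subsection{Proof of Proposition \ref{sharpH}}
Outside $\WW$ and on $\pa\WW$ we have $\beta\les1$, so \eqref{weak2} suffices. In $\WW$ we apply the identity
$r\Box\phi=-L\Lb(r\phi)+r^{-1}\Delta_{\mathbb S^2}\phi$ to the components of $H^1_I$. We then contract with
$S_i,S_j$, which are constant along $L$ and $\Lb$. For $u=H^1_I(S_i,S_j)$ and $k=|I|$, the estimates
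\eqref{n1}, \eqref{c2} and \eqref{s2} give
\[
|L\Lb(ru)|\les\tau\big(W_k|F|_k+\RR_k+V_0U_{k+1}\big)+\tau^{-1}|H^1|_{k+2}\les\Delta\tau^{-1-\nu+3\de}.
\]
This is integrable along $L$, and $|\Lb(ru)|\les\Delta$ on $\pa\WW$. Hence $|\Lb(ru)|\les\Delta$ in $\WW$. Finally,
$|\pa H^1_I|_\Sp\les\tau^{-1}\sum_{i,j}|\Lb(ru)|+\tau^{-1}|H^1|_{k+1}\les\Delta\tau^{-1}$. \qed

\subsection{Proof of Proposition \ref{sharpF}}
{\bf Step 1: bounds with a small loss.}
We have $f_0\les C_0\ve$ by \eqref{BA} and $f_n\les C_0^{1/2}\ve\tau$ by \eqref{weak1}. So \eqref{GN} with
$p=\infty$ gives $f_2\les\Delta'\tau^{2/n}$. Proposition \ref{tame}(b), with $\Delta'$ in place of $\Delta$,
then gives $b_1\les\Delta'\tau^\la$. Using also $|B|_1\les\tau^{-1+3\de}\si^{1/2}$, we obtain
\begin{equation}\label{loss}
|F|_1\les\Delta'\tau^{-1+\la}\si^{-1},\qquad |BF|_1\les\Delta'\tau^{-2+\la}\si^{-1/2},\qquad W_1\les\Delta'\tau^{-2+\la}.
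\end{equation}

\noindent{\bf Step 2: the exterior.}
Extend the constant $Q$ from $t=0$ to $\DD_T$ by $D_tQ=0$. This preserves $|Q|$. Put
\[
\Xi=\chi r^{-2}\,dt\wedge dr,\qquad \Psi=F-Q\,\Xi .
\]
By \eqref{data}, $|\Psi|\les\ve\tau^{-2-\ga}$ and $|DQ|\les\ve^2\tau^{-1-\ga}$ at $t=0$. Since $[Q,Q]=0$,
\begin{equation}\label{DQ}
D_tD_iQ=[F_{0i},Q]=[\Psi_{0i},Q].
\end{equation}
We have $d\Xi=0$, and $*\Xi$ is $\pm\chi$ times the area form of the unit sphere. Also
$|d(B\Xi)|\les\tau^{-2}U_0\les\tau^{-3}\beta$. Therefore
\begin{equation}\label{Psi}
|d_A\Psi|+|d_A*_g\Psi|\les\tau^{-2}|DQ|\,\mathbf 1_{\mathcal O}+\ve\tau^{-3}(\mathbf 1_\CC+\beta),
\qquad \mathcal O=\{r\ge(1+t)/8\}.
\end{equation}
Here $\|\tau^{-2}(\mathbf 1_\CC+\beta)\|_\ga\les1$.

For fixed $x$, the set $\mathcal O\cap\DD_T$ is a time interval starting at $0$, of length $O(r)$. On it
$\tau\approx r$, and $w_\ga$ decreases in $t$. So \eqref{DQ} and the Cauchy--Schwarz inequality in time give
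\[
\|\tau^{-1}DQ\,\mathbf 1_{\mathcal O}\|_\ga\les\ve^2\|\tau^{-2-\ga}\|_\ga+\ve\|\Psi\|_\ga\les\ve^2+\ve\|\Psi\|_\ga .
\]
We insert this and \eqref{Psi} in \eqref{en2} with $a=\ga$, and absorb the last term. The result is
$\|\Psi\|_\ga\les\ve$. Thus, on a cell of Appendix \ref{appB} which meets $q\ge0$, the root mean square of
$\tau\si\Psi$ is $\les\ve\tau^\de\si^{-\ga}$.

The first equality in \eqref{DQ} and \eqref{BA} give $|DQ|\les\ve\tau^{-1}\log(1+\tau)$ on $\mathcal O$. With
\eqref{loss} this yields $\tau\si|\Psi|_1\les\Delta'\tau^\la$. By \eqref{Lip},
$\tau\si|\Psi|\les\Delta'\tau^\la\si^{-\ga/3}$ for $q\ge0$. Since $(1-\ka)\ga/3\ge3\ka+\la$, we conclude that
\begin{equation}\label{ext}
|\Psi|\les\Delta'\tau^{-2-2\ka}\qquad\text{if } q\ge0,\ \si\gtrsim\tau^{1-\ka}.
\end{equation}

\noindent{\bf Step 3: two transport equations.}
For $r>0$ define one-forms on the unit sphere by $\alpha=F(L,\pa_\omega)$ and $\ab=F(\Lb,\pa_\omega)$. They are
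$r$ times the usual null components. If $\star$ is the suitably oriented rotation by a right angle, then
$(*F)(L,\pa_\omega)=\star\alpha$ and $(*F)(\Lb,\pa_\omega)=-\star\ab$. Define $\eta,\eb$ by
$(BF)(L,\pa_\omega)=\star\eta$ and $(BF)(\Lb,\pa_\omega)=\star\eb$.

Evaluate $d_AF=0$ and $d_A*_gF=0$ on the commuting fields $L,\Lb,\pa_\omega$. The components $F(L,\Lb)$ and
$(*F)(L,\Lb)$ are good, and rotations commute with $L$ and $\Lb$. So the terms with an angular derivative
are $O(W_1+|BF|_1)$. By \eqref{loss},
\[
D_L\ab-D_{\Lb}\alpha=O(\Delta'\tau^{-2+\la}),\qquad
D_L(-\ab+\eb)-D_{\Lb}(\alpha+\eta)=O(\Delta'\tau^{-2+\la}).
\]
By \eqref{basic}, $|D_L\eb|\les|BF|_1$. Since $\eta$ is a component of $BF$ tangent to the cones, \eqref{c3} gives
\[
|D_{\Lb}\eta|\les|BF|_1+\tau|dq\wedge D_R(BF)|\les|BF|_1+\tau V_0|F|_1+\tau U_0W_1 .
\]
We add and subtract the two equations, and use \eqref{loss}, \eqref{weak2} and Lemma \ref{Vlem}:
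\begin{align}
|D_{\Lb}(2\alpha+\eta)|&\les\Delta'\tau^{-2+\la},\label{tr1}\\
|D_L\ab|&\les\Delta'\big(\tau^{-2+2\la}+\tau^{-1-\ga/4}\si^{-1}\big).\label{tr2}
\end{align}

Start from a point $y\in\DD_T$ with $q\le0$, and follow $-\Lb$ until $q=\tau(y)^{1-\ka}$ or $t=0$. Along this
path $\tau$ decreases and stays comparable to $\tau(y)$. At the endpoint \eqref{ext} applies. Since
$\Xi(L,\pa_\omega)=0$, it gives $|\alpha|\les\Delta'\tau^{-1-2\ka}$ there. We also have
$|\eta|\les\Delta'\tau^{-1+\la}\si^{-1/2}$ everywhere. Integrating \eqref{tr1} gives
\begin{equation}\label{alpha}
|\alpha|\les\Delta'\tau^{-1+\la}\big(\tau^{-\ka}+\si/\tau+\si^{-1/2}\big)\qquad\text{for } q\le0 .
\end{equation}

\noindent{\bf Step 4: the interior.}
Let $1\le\rho'\le\rho\le T$. On the region $\{q\le-\rho^{1/2},\ \tau\le\rho'\}$ we apply the divergence
theorem to the Minkowski current $\bT(F,F)(X,\cdot)$, where
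\[
X=(t^2+r^2)\pa_t+2tr\pa_r=\tfrac12\big((t+r)^2L+q^2\Lb\big).
\]
The field $X$ is conformally Killing and $\bT$ is trace free. Also $d_AF=0$ and $d_A*F=-d_A(BF)$. So by
\eqref{loss} the divergence is bounded by a constant times
\[
|i_XF|\,|d_A(BF)|\les\big(\tau^2|F|_\G+\si^2|F|\big)\si^{-1}|BF|_1\les\Delta'^2\tau^{-2+2\la}\si^{-3/2}.
\]
Its integral over the region is $\les\Delta'^2\rho^{3/4+2\la}$.

On the cone $q=-\rho^{1/2}$ we have $\tau\ge\rho^{1/2}$, $\bT_{LL}=r^{-2}|\alpha|^2$ and
$|\bT_{L\Lb}|\les|F|_\G^2$. By \eqref{alpha} and \eqref{loss}, the incoming flux is bounded by
\[
\int\big(\tau^2|\alpha|^2+\rho\,\tau^2|F|_\G^2\big)\,dr\,d\omega
\les\Delta'^2\rho^{2\la}\int_{\rho^{1/2}}^\rho\big(\tau^{-2\ka}+\rho\tau^{-2}+\rho^{-1/2}\big)d\tau
\les\Delta'^2\rho^{1-2\ka+2\la}.
\]
The field $X-q^2\pa_t$ is a nonnegative multiple of $L$. Hence the flux density through $\tau=\rho'$ is
$\gtrsim\si^2|F|^2$. Integrating in $\rho'$, we obtain
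\[
\int_{\{q\le-\rho^{1/2},\ \tau\le\rho\}}\si^2|F|^2\,dxdt\les\Delta'^2\rho^{2-2\ka+2\la}.
\]

Consider a cell containing a point with $q\le0$, $\si\ge\tau^{1-\ka}$ and $\tau\ge\tau_0$. Let $\rho$ be the
maximum of $\tau$ on the cell. If $\tau_0$ is large, the cell lies in $\{q\le-\rho^{1/2}\}$. Its volume is
comparable to $\tau^3\si$, so the root mean square of $\tau\si F$ on it is $\les\Delta'\tau^{\la-\ka/2}$.
By \eqref{Lip} and \eqref{loss},
\begin{equation}\label{int}
\tau\si|F|\les\Delta'\tau^{\la-\ka/6}\le\Delta'\tau^{-\ka/10}\qquad\text{if } q\le0,\ \si\ge\tau^{1-\ka},\ \tau\ge\tau_0.
\end{equation}

\noindent{\bf Step 5: the wave zone.}
Outside $\WW$, the estimate \eqref{goal} follows from \eqref{ext} and \eqref{int}, and from \eqref{loss} when
$\tau\le\tau_0$. On $\pa\WW$ we have $\si\approx\tau^{1-\ka}$, so the second term of \eqref{goal} is bounded by the
first. Hence $|\ab|\les\Delta'\si^{-1-\ka/10}$ on $\pa\WW$. Integrating \eqref{tr2} from there gives, in $\WW$,
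\[
|\ab|\les\Delta'\big(\si^{-1-\ka/10}+\tau_1^{-1+2\la}+\tau_1^{-\ga/4}\si^{-1}\big)\les\Delta'\si^{-1-\ka/10}.
\]
In $\WW$ we also have $|F|_\G\les\Delta'\tau^{-2+\la}\les\Delta'\tau^{-1}\si^{-1-\ka/10}$. Since
$|F|\les|F|_\G+r^{-1}|\ab|$, the proof is complete. \qed

\section{Energy estimates and end of the proof}
\subsection{The top order energy}\label{closing}
\begin{prop}\label{top}
We have $\EE(T)\les\ve+\Delta^2$.
\end{prop}
\begin{proof}
Let $|I|\le N$. We apply \eqref{en1} with $a=\ga$ to the components of $H^1_I$, and \eqref{en2} with
$a=\de/2$ to $F_I$. By \eqref{init}, the data terms are $\les\ve^2\int_{\mathbb R^3}\jr^{-3-\de}dx\les\ve^2$.

In the first sum of \eqref{s1} one factor has order at most $N/2$, so it is $\les\Delta\tau^{-1}$ by
Proposition \ref{sharpH}. The second sum is covered by \eqref{tame1}, and $\RR_N$ by Lemma \ref{source}. Hence
\[
\|\tau\Boxr H^1_I\|_\ga\les\ve+\Delta^2 .
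\]

For the curvature, the Leibniz rule gives
\[
d_A*_gF_I=d_A(*_gF)_I-\sum_{|J|+|J'|=|I|,\ |J|\ge1}c\,d_A(B_JF_{J'}).
\]
We estimate $d_AF_I$ and $d_A(*_gF)_I$ by \eqref{tame1}, and the sum by \eqref{c3} and \eqref{prod1}. This gives
\[
\|\tau\,d_AF_I\|_\flat+\|\tau\,d_A*_gF_I\|_\flat\les\Delta^2 .\qedhere
\]
\end{proof}

\subsection{Proof of Theorem \ref{boot}}
By Propositions \ref{sharpF} and \ref{top}, the bounds \eqref{BA} imply
\[
\EE(T)\le C(\ve+C_0^2\ve^2),\qquad \sup_{\DD_T}\tau\si|F|\le CC_0^{1-1/n}\ve,
\]
with $C$ independent of $C_0$ and $T$. We choose $C_0$ large and then $\ve_0$ small. Both inequalities in
\eqref{BA} are then improved by a factor $1/2$. The two quantities are continuous in $T$, so \eqref{BA} holds
as long as the solution exists.

Suppose that the solution exists on $\{\tau<T^*\}$ with $T^*$ finite. By Lemma \ref{weak}, $H$ is small, and
$\pa H$, $F$ and their covariant derivatives up to order $N-3$ are bounded. In the temporal gauge
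$\pa_tA_i=F_{0i}$. An ordinary derivative of $F$ of order $k$ differs from the covariant one by terms
involving at most $k-1$ derivatives of $A$ and $F$. By induction on $k$ and integration in $t$, the
unknowns are bounded in $C^2$. So the solution continues past $T^*$. \qed

\subsection{Proof of Theorem \ref{main}}
The estimates \eqref{thm1}--\eqref{thm3} follow from \eqref{weak1}, the form of $H^0$, and \eqref{goal}. The
hypotheses are invariant under time reversal, so the solution extends to all of $\mathbb R^{3+1}$. It is
globally hyperbolic because $g$ is uniformly close to $m$. It remains to prove completeness, which also
shows that the development is maximal.

Write $g^{-1}=\varphi\,(m+K)$, so that $\varphi\approx1$ and $|\pa\varphi|\les U_0$. Consider a future directed
causal geodesic in $t\ge0$, with affine parameter $s$ and momentum covector $p$. Put $E=-p_0$ and $\xi=p/E$.
Then $|\xi|\approx1$ and $dt/ds\approx E$. Define $\vartheta\ge0$ by
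\[
\vartheta^2=|\xi-dq|^2-(m+K)(\xi,\xi),
\]
which is a sum of two nonnegative terms. A direct computation gives
\[
2(m+K)(dq,\xi)=-\vartheta^2+K(dq,dq)-K(\xi-dq,\xi-dq).
\]
Hence $dq/dt\le-c\vartheta^2+C\si V_0$. Multiplying by $\si^{-3/2}$ and using Lemma \ref{Vlem}, we get
$\int\si^{-3/2}\vartheta^2dt\les1$. Hamilton's equation $dE/ds=\frac12(\pa_tg^{-1})(p,p)$ gives
\[
\Big|\frac{d\log E}{dt}\Big|\les V_0+U_0\vartheta\les\tau^{-1-\ga/2}+\tau^{-2+6\de}\si^{1/2}+\si^{-3/2}\vartheta^2 .
\]
The right side is integrable in $t$. So $E$ is bounded, and the geodesic and its momentum stay in a compact
set on each bounded interval of $s$. The geodesic is therefore future complete. The same argument applies to
the past. \qed

\appendix
\section{A Hardy inequality in $L^p$}
The following is an $L^p$ version, along the curves of $R$, of the Hardy inequality in \cite[Appendix B]{LR}.

\begin{lemma}\label{hardy}
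Let $a\in\{\ga,\de/2\}$ and $2\le p\le2N$. Let $\DD'$ be $\DD_T$ or $\DD_T\cap\{q\ge-\tau^{1/2}\}$. If $u\ge0$ is
bounded and Lipschitz along $R$, then
\[
\int_{\DD'}u^p\,d\mu_a\les\int_{\DD'}|\si Ru|^p\,d\mu_a+\int_{\DD_T\cap\{t=0\}}\tau^{-4-2\de}w_a\,u^p\,dx .
\]
\end{lemma}
\begin{proof}
We have $dxdt\approx r^2\,dq\,d\tau\,d\omega$. Fix $(\tau,\omega)$. Then $q$ ranges over an interval whose upper end
lies on $t=0$. The function $w_a/\si$ has derivative comparable to $w_a/\si^2$, and $r$ increases with $q$. So
$R(r^2w_a/\si)\gtrsim r^2w_a/\si^2$. Integrate $R(u^pr^2w_a/\si)$ and drop the term at the lower end, which has
the good sign:
\[
\int u^p\,\frac{r^2w_a}{\si^2}\,dq\les\frac{r^2w_a}{\si}\,u^p\Big|_{t=0}+\int u^{p-1}|\si Ru|\,\frac{r^2w_a}{\si^2}\,dq .
\]
Apply Young's inequality, multiply by $\tau^{-3-2\de}$, and integrate in $(\tau,\omega)$. On $t=0$ we use
$\si\approx\tau$ and $d\tau\le dr$.
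\end{proof}

\section{Gauge-covariant Sobolev and interpolation inequalities}\label{appB}
Fix a large constant $T_0$. For $T\ge T_0$ we cover $\DD_T$, with bounded overlap, by {\it cells} contained in
$\DD_T$. Each cell is a diffeomorphic image of $[0,1]^4$. The following properties hold with uniform constants.
\begin{itemize}
\item On a cell, $\tau$, $\si$ and $w_a$ vary by bounded factors, and the Jacobian is comparable to $\tau^3\si$.
\item The coordinate fields of the cube and the fields of $\ZZ$ are linear combinations of each other, with
coefficients bounded in $C^N([0,1]^4)$.
\end{itemize}
To construct the cells, cover $\DD_{T_0}$ by finitely many. Cover the rest by layers $\rho\le\tau\le2\rho$ with
$T_0/2\le\rho\le T/2$. Where $|q|\le\rho/10$ in such a layer, use the coordinates $(\tau,q,\omega)$. Let $\omega$
range over one of finitely many coordinate squares, and $q$ over $[-1,1]$ or an interval $\pm[u,2u]$. The
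fields $\rho\pa_\tau$, $\si\pa_q$, $\pa_\omega$ are equivalent to $\ZZ$ by \eqref{Zid}. On the rest of the layer
$\si\approx\rho$, and $\ZZ$ is equivalent to $\{\rho\pa_\mu\}$. After rescaling by $\rho$ the layers form a
uniformly smooth family of compact manifolds with corners, so a bounded number of cells covers this part.

\begin{lemma}
Let $\Phi$ be a real or $\mathfrak g$-valued tensor. On each cell, with $L^p$ norms taken for the normalized
volume and with constants independent of the connection,
\begin{align}
\|\Phi\|_{L^\infty}&\les\big\||\Phi|_3\big\|_{L^2},\label{Sob}\\
\|\Phi\|_{L^\infty}&\les\|\Phi\|_{L^2}^{1/3}\,\big\||\Phi|_1\big\|_{L^\infty}^{2/3},\label{Lip}\\
\big\||\Phi|_k\big\|_{L^{pl/k}}&\les\|\Phi\|_{L^\infty}^{1-k/l}\,\big\||\Phi|_l\big\|_{L^p}^{k/l},
\qquad 0<k\le l\le N,\quad p\in\{2,\infty\}.\label{GN}
\end{align}
Consequently, on $\DD_T$,
\begin{gather}
|\Phi|\les\tau^{-1+\de}(\si w_a)^{-1/2}\,\big\||\Phi|_3\big\|_a,\label{KS}\\
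\big\|\tau\si|\Phi|_k\big\|_{L^{2N/k}(\mu)}\les\|\tau\si\Phi\|_{L^\infty}^{1-k/N}\,
\big\|\tau\si|\Phi|_N\big\|_{L^2(\mu)}^{k/N}.\label{GNglobal}
\end{gather}
\end{lemma}
\begin{proof}
On the cube, $|\Phi|_k$ is comparable to the sum of $|D_{i_1}\cdots D_{i_j}\Phi|$ over all ordered strings of
length $j\le k$. This uses only the Leibniz rule. No derivatives are commuted, so no curvature appears.

Kato's inequality $|\pa|\Phi||\le|D\Phi|$ and the embeddings $W^{1,2}\subset L^4$, $W^{1,4}\subset L^8$,
$W^{1,8}\subset L^\infty$ give \eqref{Sob}.

Let $h=\sup|\Phi|$ and $h_1=\sup|\Phi|_1$. By Kato's inequality, $|\Phi|\ge h/2$ on a set of measure
$\gtrsim(h/h_1)^4$. This gives \eqref{Lip}.

For \eqref{GN} let $p_k=pl/k$, with $p_0=\infty$. For vector-valued functions on $[0,1]$ and $0<k<l$, the
Gagliardo--Nirenberg inequality \cite{Ni} gives
\[
\|u'\|_{p_k}^2\les\|u\|_{p_{k-1}}\big(\|u\|_{p_{k+1}}+\|u''\|_{p_{k+1}}\big).
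\]
Parallel transport is an isometry. So the same inequality holds for $D_i$ on each coordinate line, and by
H\"older's inequality it holds on the cube. Apply it to the outermost derivative in each string, and use
H\"older's inequality for the empty string. The numbers $A_k=\||\Phi|_k\|_{p_k}$ then satisfy
$A_k^2\les A_{k-1}A_{k+1}$. Hence $A_k\les A_0^{1-k/l}A_l^{k/l}$.

The estimate \eqref{KS} is \eqref{Sob} combined with the volume of a cell. For \eqref{GNglobal}, take $p=2$ and
$l=N$ in \eqref{GN} and raise it to the power $2N/k$. Both sides are then linear in the measure. On a cell the
density of $\mu$ and the weight $\tau\si$ are comparable to constants, so we may insert them and sum over the cells.
\end{proof}

\end{document}
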